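\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm, fullpage, tikz-cd}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\kbar}{\overline{k}}
\newcommand{\Fbar}{\overline{F}}
\newcommand{\Lt}{\widetilde{L}}
\newcommand{\EE}{\mathbf E}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\defi}[1]{\textsf{#1}}

\title{On the number of low degree points in the fibers of a map of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every $d$ there is a constant $c(d)$ such that, for any nonconstant morphism of curves over a number field, all but finitely many fibers contain at most $c(d)$ points of degree at most $d$ over $\Q$. The constant is independent of the curves and of the morphism, and the points range over all fields of degree at most $d$ at once. For points of bounded degree over an arbitrary number field, we show that large fibers come, up to a map of bounded degree, from covers whose Galois closure has genus at most $1$. This answers the bounded degree form of Zieve's question on the near-injectivity of rational functions.
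\end{abstract}

\maketitle

\section{Introduction}

Let $f\colon X\to Z$ be a nonconstant morphism of curves over a number field $k$. A single fiber of $f$ can contain any number of rational points, but it is hard to make this happen in infinitely many fibers. The standard examples are $x\mapsto x^m$ and isogenies of elliptic curves. There the number of rational points in a fiber is limited by the roots of unity in $k$, or by the torsion theorems of Mazur~\cite{Mazur} and Merel~\cite{Merel}. Zieve, and Carney, Hortsch, and Zieve, have asked whether all rational functions behave in this way: is there a constant $c(k)$ such that every nonconstant $f\in k(x)$ is at most $c(k)$-to-one on $\mathbb P^1(k)$ outside a finite set? (See~\cite[\S1]{CZ}.)

Merel's theorem treats all fields of a given degree together, so it is natural to pose the question for the set of \emph{all} points of bounded degree. This does not reduce to the case of a fixed field, even with a constant depending only on the degree. Each of infinitely many fields would contribute its own exceptional set, and the points of one fiber may generate many different fields. We prove that the answer is nevertheless affirmative, for curves of every genus.

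\begin{theorem}\label{thm:Main}
For every positive integer $d$ there is a constant $c(d)$ with the following property. Let $f\colon X\to Z$ be a nonconstant morphism of curves over a number field $k$. Then for all but finitely many $z\in Z(\kbar)$,
\[
  \#\{x\in f^{-1}(z) : [k(x):\Q]\le d\}\le c(d).
\]
\end{theorem}

Applied to the quadratic points of an elliptic curve and the quotient by its rational torsion subgroup, Theorem~\ref{thm:Main} gives back Merel's theorem, which is one of the ingredients of the proof. It also has the following consequences.

\begin{cor}\label{cor:Poly}\hfill
\begin{enumerate}
  \item A nonconstant morphism of curves over a number field $k$ is at most $c([k:\Q])$-to-one on $k$-points outside a finite set.
  \item Let $P\in\Q[t,x]$ be irreducible. For all but finitely many $\alpha\in\Qbar$ of degree at most $d$, the polynomial $P(\alpha,x)$ has at most $d^2c(d^2)$ roots of degree at most $d$ over $\Q$.
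\end{enumerate}
\end{cor}

We deduce Theorem~\ref{thm:Main} from a description of the large fibers in which the constants do not depend on $k$ at all. Call a nonconstant morphism of curves \defi{special} if its Galois closure over $\kbar$ has genus at most $1$. Power maps, Chebyshev polynomials, isogenies, and Latt\`es maps are special. For $z\in Z(\kbar)$, put
\[
  X_d(z):=\{x\in f^{-1}(z) : [k(x):k]\le d\}.
\]

\begin{theorem}\label{thm:Structure}
For every positive integer $d$ there is a constant $N(d)$ with the following property. Let $f\colon X\to Z$ be a nonconstant morphism of curves over a number field $k$. There are finitely many commutative diagrams of curves over $\kbar$
\begin{equation}\label{eq:Diagram}
\begin{tikzcd}
  X \arrow{r} \arrow{d}{u} & Z' \arrow{r} \arrow{d} & Z\\
  X_0 \arrow{r}{v} & Z_0
\end{tikzcd}
\end{equation}
in which the top row composes to $f$, $\deg u\le 2d^4$, and $v$ is special, such that the following holds. For all but finitely many $z\in Z(\kbar)$ with $\#X_d(z)>N(d)$, one of these diagrams is defined over $k(z)$ and has $X_d(z)$ contained in a single fiber of $X\to Z'$.

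If $X$ has genus $g$, the same is true with $2\cdot10^8(2g+1)^2d^{15}$ in place of $N(d)$, and then we may take $\deg u\le d$ and $Z_0=Z'$.
\end{theorem}

\begin{cor}\label{cor:Indecomposable}
Let $k$ be any number field, and let $f\in k(x)$ be indecomposable over $\kbar$ and not special. Then all but finitely many fibers of $f$ contain at most $2\cdot 10^8d^{15}$ points of degree at most $d$ over $k$.
\end{cor}

The finite exceptional sets come from Faltings's theorem, and our proof does not compute them. We make no attempt to optimize the constants.

\subsection{Prior work}
For a fixed field, Carney, Hortsch, and Zieve~\cite{CHZ} have announced that polynomials over $\Q$ are at most $6$-to-one on $\Q$ outside a finite set. Corvaja and Zannier~\cite{CZ} record the question for rational functions as still under investigation. In this setting Faltings's theorem reduces the problem to computing genera of auxiliary curves. For indecomposable maps of large degree one can then appeal to the classification of monodromy groups by Neftin and Zieve~\cite{NZ}. Their work also contains the idea that inertia generators whose cycles nearly all have the same length are restricted by the Riemann--Hurwitz formula to a few types, and we use it in Section~\ref{sec:BoundedGenus}.

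For points of bounded degree, the genus must be replaced by the gonality~\cite{AH,Frey}, which is not determined by ramification data. Ellenberg, Hall, and Kowalski~\cite{EHK} bound gonality from below in families of covers of a fixed curve whose monodromy graphs expand. The work closest to ours is that of Kadets and Neftin~\cite{KN}, who study the finiteness of reducible fibers above points of degree $d$ by means of Castelnuovo--Severi inequalities on resolvent curves. Their conclusions are stronger than ours where they apply, but they require the number of branch points to exceed a multiple of $d$, and they mainly concern indecomposable maps. They point out that the higher degree versions of the classical problems in this area had not been explored. Theorem~\ref{thm:Main} makes no assumption on the monodromy group or on the branch points.

Our group theory does not use the classification of finite simple groups. It rests on the method of atoms from the study of connectivity in vertex-transitive graphs, due to Watkins~\cite{Watkins} and Mader~\cite{Mader} and developed for groups by Hamidoune~\cite{Hamidoune}. See~\cite{DM} for related structure theorems.

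\subsection{Outline}
Section~\ref{sec:Background} fixes notation and collects the results that we quote. In Section~\ref{sec:Groups} we show that a subset of a transitive $G$-set which is almost invariant in sufficiently many directions is almost empty or almost everything. In Section~\ref{sec:Geometry} we apply this to fixed point sets of inertia elements and prove Theorem~\ref{thm:Geometric}, the geometric form of Theorem~\ref{thm:Structure}. Theorems~\ref{thm:Structure} and~\ref{thm:Main} are proved in Sections~\ref{sec:ProofStructure} and~\ref{sec:ProofMain}. Section~\ref{sec:Examples} shows that $c(d)\gg d^2$ and that both vertical maps in~\eqref{eq:Diagram} are needed.

\section{Background and notation}\label{sec:Background}

\subsection{Conventions}
Throughout, $k$ is a field of characteristic $0$ with algebraic closure $\kbar$. Curves are smooth, projective, and geometrically integral, and a \defi{map} of curves is a nonconstant morphism. A \defi{function field} is the function field of a curve over $\kbar$. Subfields of function fields are assumed to contain $\kbar$, and embeddings are $\kbar$-linear. An extension of function fields is \defi{special} if its Galois closure has genus at most $1$.

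For an element $\psi$ of a function field $L$, we write $\deg_L\psi$ for the degree of its polar divisor. The gonality $\gon(L)$ is the least degree of a nonconstant element, and $g(L)$ is the genus.

\subsection{Degrees of functions}

\begin{lemma}\label{lem:Degrees}
Let $L$ be a function field.
\begin{enumerate}
  \item If $M/L$ is a finite extension and $\psi\in M$, then every coefficient of the characteristic polynomial of $\psi$ over $L$ has degree at most $\deg_M\psi$ in $L$. In particular $\gon(L)\le\gon(M)$.
  \item If $g(L)\le g$, then $L$ is generated by a $\kbar$-subspace $V$ whose elements all have degree at most $2g+1$.
  \item If $\gon(L)\le\gamma$ and $L$ is generated by elements of degree at most $a$, then $g(L)\le\gamma^2a$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The polar divisor of each coefficient is bounded by the pushforward of the polar divisor of $\psi$. If $\psi$ is nonconstant, so is some coefficient.

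(2) Take the Riemann--Roch space of an effective divisor of degree $2g+1$. Such a divisor is very ample.

(3) Let $\varphi$ be nonconstant of degree at most $\gamma$. At most $\gamma$ of the given generators suffice to generate $L$ over $\kbar(\varphi)$. Hence $L=\kbar(\varphi,\psi)$ for a $\kbar$-linear combination $\psi$ of these, and $\deg_L\psi\le\gamma a$. Riemann's inequality~\cite[Cor.~3.11.4]{Stichtenoth} gives $g(L)\le\deg_L\varphi\cdot\deg_L\psi$.
\end{proof}

\subsection{Monodromy and ramification}\label{sec:Monodromy}
Let $L/K$ be an extension of function fields, with Galois closure $\Lt$ and Galois group $G$. Then $G$ acts transitively on $\Omega=\Hom_K(L,\Lt)$, and the stabilizer $G_s$ of $s\in\Omega$ has fixed field $s(L)$. The blocks of this action are the fibers of the restriction maps $\Omega\to\Hom_K(M,\Lt)$, where $K\subset M\subset L$.

For each place $b$ of $K$, choose a generator $\sigma_b\in G$ of an inertia group above $b$. For a subgroup $J\le G$ and $\rho\in G$, let $e_{b,J}(\rho)$ be the length of the cycle of $\sigma_b$ through $\rho J\in G/J$. Thus $e_{b,J}(\rho)$ divides $j$ if and only if $\rho^{-1}\sigma_b^j\rho\in J$. The symbols $\Pr$ and $\EE$ always refer to a uniformly random $\rho\in G$.

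The places of $\Lt^J$ above $b$ correspond to the cycles of $\sigma_b$ on $G/J$, so there are $[G:J]\,\EE(1/e_{b,J})$ of them. Write $R(M'/M)=2g(M')-2-[M':M](2g(M)-2)$ for the degree of the ramification divisor of an extension $M'/M$. Counting places shows that for $J'\le J\le G$,
\begin{equation}\label{eq:Ramification}
  R(\Lt^{J'}/\Lt^{J})=[G:J']\sum_b\EE\Big(\frac1{e_{b,J}}-\frac1{e_{b,J'}}\Big).
\end{equation}

\subsection{Points of bounded degree}
We use two arithmetic results. The first is a consequence of Faltings's theorem on subvarieties of abelian varieties~\cite{Faltings}.

\begin{theorem}[{\cite[Prop.~2]{Frey}, see also \cite{AH}}]\label{thm:Frey}
If a curve $Y$ over a number field $k$ has infinitely many points of degree at most $d$ over $k$, then $\gon(\kbar(Y))\le2d$.
\end{theorem}

\begin{theorem}[\cite{Merel}]\label{thm:Merel}
The order of the torsion subgroup of $E(k)$, for an elliptic curve $E$ over a number field $k$, is bounded in terms of $[k:\Q]$.
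\end{theorem}

\section{Almost invariant subsets of transitive $G$-sets}\label{sec:Groups}

The goal of this section is the following proposition.

\begin{prop}\label{prop:AlmostInvariant}
Let a finite group $G$ act transitively on a set $\Omega$ of size $n$, and let $C\ge1$. Let $S\subset\Omega$ be contained in no block other than $\Omega$, and assume $\#S>26C^2$. If $B\subset\Omega$ satisfies
\[
  \Pr(\rho s\in B \textup{ and } \rho s'\notin B)\le C/n\qquad\textup{for all }s,s'\in S,
\]
then $B$ or its complement has at most $2C$ elements.
\end{prop}

In Section~\ref{sec:Cosets} we show that a union of cosets of a large subgroup cannot be almost invariant without being invariant. In Section~\ref{sec:Atoms} we produce a large subgroup, and in Section~\ref{sec:ProofAlmostInvariant} we combine the two.

\subsection{Unions of cosets}\label{sec:Cosets}

\begin{lemma}\label{lem:Cosets}
Let $J\le G$ be finite groups, let $A\subset G$ satisfy $AJ=A$, and let $t\in G$. Then either $At=A$ or $\#(At\setminus A)\ge\#J$.
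\end{lemma}
\begin{proof}
We may assume $t\notin J$. Consider the simple graph on $G/J$ with edges $\{\rho J,\rho tJ\}$ for $\rho\in G$. The group $G$ is transitive on its vertices and on its edges. Let $w$ be the valency, and let $e$ be the number of edges with exactly one end in $A/J$. There are $w[G:J]/2$ edges, so each arises from $2\#J/w$ elements $\rho$. Counting the $\rho$ for which exactly one of $\rho$ and $\rho t$ lies in $A$ gives $\#(At\setminus A)=e\cdot\#J/w$. The edge connectivity of a finite connected vertex-transitive graph equals its valency (\cite{Mader}, see also \cite[Lemma~3.3.3]{GR}). Applying this to each component shows that $e=0$ or $e\ge w$.
\end{proof}

\subsection{Atoms}\label{sec:Atoms}
Fix a subgroup $H$ of a finite group $G$. For $A\subset G$ and $t\in G$, put
\[
  \|A\|:=\#A/\#H,\qquad \delta_A(t):=\|At\setminus A\|=\tfrac12\|At\,\triangle\,A\|.
\]
Then $\delta_A(t^{-1})=\delta_A(t)$ and $\delta_A(tt')\le\delta_A(t)+\delta_A(t')$. Fix also a nonempty set $T=T^{-1}\subset G$, let $N=\|T\|$, and let $\kappa(A)$ be the average of $\delta_A(t)$ over $t\in T$.

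Up to a constant factor, $\kappa(A)$ is the number of edges leaving $A$ in the Cayley graph of $(G,T)$. So $\kappa$ is unchanged by left translation and by taking complements, and it satisfies the usual inequalities for cuts,
\begin{align}
  \kappa(A\cap A')+\kappa(A\cup A')&\le\kappa(A)+\kappa(A'),\label{eq:Sub1}\\
  \kappa(A\setminus A')+\kappa(A'\setminus A)&\le\kappa(A)+\kappa(A').\label{eq:Sub2}
\end{align}
For $a\in A$ there are at most $\#A$ elements $t$ with $at\in A$, so $\kappa(A)\ge\|A\|(1-\|A\|/N)$. In particular,
\begin{equation}\label{eq:Gap}
  \kappa(A)\le C\ \textup{ and }\ \|A\|\le N/2\quad\Longrightarrow\quad\|A\|\le2C.
\end{equation}
Call $A$ \defi{balanced} if $AH=A$, $\|A\|>2C$, and $\|G\setminus A\|>2C$.

\begin{lemma}\label{lem:Atom}
Assume that $N\ge8C$ and that some balanced set $B$ has $\kappa(B)\le C$. Then there is a proper subgroup $A$ of $G$, containing $H$, with $\|A\|>N/2$ and $\kappa(A)\le C$.
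\end{lemma}
\begin{proof}
Among the balanced sets that minimize $\kappa$, let $A$ have the fewest elements. After a left translation, $1\in A$. We have $\kappa(A)\le C$, so $\|A\|>N/2$ by~\eqref{eq:Gap}. Since $G\setminus A$ is also a minimizer, $\#A\le\#G/2$.

Suppose that a left translate $A'\ne A$ of $A$ meets $A$. Note that $\|G\setminus(A\cup A')\|\ge\|A\cap A'\|$. If $\|A\cap A'\|>2C$, then $A\cap A'$ and $A\cup A'$ are therefore balanced, and $A\cap A'$ is a minimizer by~\eqref{eq:Sub1}. If $\|A\cap A'\|\le2C$, then $\|A\setminus A'\|=\|A'\setminus A\|>N/2-2C\ge2C$. In that case both differences are balanced, and $A\setminus A'$ is a minimizer by~\eqref{eq:Sub2}. Either way we contradict the choice of $A$.

Hence $a^{-1}A=A$ for all $a\in A$, so $A$ is a subgroup. It is proper and contains $H$ because it is balanced.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:AlmostInvariant}}\label{sec:ProofAlmostInvariant}
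Fix $s_0\in S$, let $H=G_{s_0}$, and identify $B$ with $\{\rho\in G:\rho s_0\in B\}$. Let
\[
  T=\{t\in G:\delta_B(t)\le C\}.
\]
Then $T=T^{-1}=TH$. By hypothesis, $T$ contains every $t$ with $ts_0\in S$. Hence $N=\|T\|>26C^2$. Moreover $\langle T\rangle$ contains $H$, so $\langle T\rangle s_0$ is a block containing $S$, and therefore $T$ generates $G$. Clearly $\kappa(B)\le C$.

Assume for a contradiction that $B$ is balanced, and let $A$ be the subgroup given by Lemma~\ref{lem:Atom}. Then
\[
  \|A\|\cdot\|T\setminus A\|/N=\kappa(A)\le C.
\]
Since $\|A\|>N/2$, we get $\|T\setminus A\|<2C$, so $\|T\cap A\|\ge N/2$. Since $T$ generates $G$, we have $\|T\setminus A\|\ge1$, so $\|A\|\le CN$.

Let $J$ be the subgroup generated by $T\cap A$. The set $T\cap A$ is symmetric, contains $1$, and has density at least $1/(2C)$ in $J$. Along a geodesic in the Cayley graph of $(J,T\cap A)$, the closed neighborhoods of every third vertex are pairwise disjoint, so this graph has diameter less than $6C$. It follows that $\delta_B(t)\le6C^2$ for all $t\in J$.

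For a left coset $Q$ of $J$, let $p_Q$ be the density of $B$ in $Q$. Let $B'$ be the union of the cosets with $p_Q>1/2$. The average of $\delta_B$ over $J$ equals $\|J\|\sum_Qp_Q(1-p_Q)$, so
\[
  \|B\,\triangle\,B'\|=\|J\|\sum_Q\min(p_Q,1-p_Q)\le12C^2.
\]
Thus $\delta_{B'}(t)\le C+12C^2<N/2\le\|J\|$ for all $t\in T$. By Lemma~\ref{lem:Cosets}, $B't=B'$ for all $t\in T$, so $B'$ is empty or all of $G$. Then $\|B\|$ or $\|G\setminus B\|$ is at most $12C^2\le N/2$, and hence at most $2C$ by~\eqref{eq:Gap}. This is the desired contradiction.\qed

\section{Fiber products with a curve of bounded gonality}\label{sec:Geometry}

Let $f\colon X\to Z$ and $h\colon Y\to Z$ be maps of curves over $k$, and let $d$ be a positive integer. Put $L=\kbar(X)$ and $F=\kbar(Y)$, fix an algebraic closure $\Fbar$ of $F$, and define
\[
  S=S(f,h):=\{s\in\Hom_{\kbar(Z)}(L,\Fbar) : [F\cdot s(L):F]\le d\}.
\]
The orbits of $\Gal(\Fbar/F)$ on $S$ correspond to the geometric components of $X\times_ZY$ of degree at most $d$ over $Y$. Assume that $S$ is nonempty, and let
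\[
  K_S:=\{\psi\in L : s(\psi)=s'(\psi)\textup{ for all }s,s'\in S\}.
\]
Call a subfield of $L$ \defi{stable} if it is preserved by $\Gal(\kbar/k)$. By Galois descent, inclusions of stable function fields come from maps of curves over $k$.

\begin{theorem}\label{thm:Geometric}
Assume that $\gon(F)\le\gamma$.
\begin{enumerate}
  \item Suppose $g(L)\le g$, and put $C=672\gamma^2d^4(2g+1)$. If $\#S>26d^3C^2$, then there is a stable field $L_0$ with $K_S\subset L_0\subset L$ such that $[L:L_0]\le d$ and $L_0/K_S$ is special.
  \item There is a constant $N_0$, depending only on $\gamma$ and $d$, with the following property. If $\#S>N_0$, then there are stable function fields $K_0\subset L_0\subset L$ such that $K_0\subset K_S$, $[L:L_0]\le\gamma d^3$, and $L_0/K_0$ is special.
\end{enumerate}
\end{theorem}

We begin with a reduction that is in force throughout the section. The common restriction of the $s\in S$ to $K_S$ takes values in $F$, because $\Gal(\Fbar/F)$ preserves $S$. If $\alpha\in\Gal(\kbar/k)$ is extended from $F$ to $\Fbar$, then $s\mapsto\alpha s\alpha^{-1}$ permutes $S$. So $K_S$ is stable and the embedding $K_S\to F$ is $\Gal(\kbar/k)$-equivariant. Thus $f$ and $h$ factor, over $k$, through a curve $Z'$ with $\kbar(Z')=K_S$. Replacing $Z$ by $Z'$ does not change $S$, so we assume that
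\[
  K:=\kbar(Z)=K_S.
\]
We use the notation $\Lt\subset\Fbar$, $G$, $\Omega$, $\sigma_b$ of Section~\ref{sec:Monodromy} for the extension $L/K$, and put $n=\#\Omega$. The equality $K=K_S$ says that $S$ is contained in no block other than $\Omega$.

Part (1) is proved in Sections~\ref{sec:Compare} and~\ref{sec:BoundedGenus}. In Sections~\ref{sec:Descent} and~\ref{sec:ProofGeometric} we reduce part (2) to part (1).

\subsection{Comparing ramification indices}\label{sec:Compare}
Let $D\le G$ consist of the elements that preserve each orbit of $\Gal(\Fbar/F)$ on $S$. Then $D$ contains the image of $\Gal(\Fbar/F)$ and has the same orbits on $S$. In particular these orbits have size at most $d$. The field $F_D:=\Lt^D$ lies in $F$, so $\gon(F_D)\le\gamma$. For $s\in S$ we abbreviate $e_{b,G_s}$ to $e_{b,s}$. Thus $e_{b,s}(\rho)$ is the length of the cycle of $\sigma_b$ through $\rho s$.

\begin{lemma}\label{lem:Compare}
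Let $g$ and $C$ be as in Theorem~\textup{\ref{thm:Geometric}(1)}. Let $b$ be a place of $K$, let $s\in S$, and let $1\le j\le6$. The probability that exactly one of the conditions
\[
  \sigma_b^j\textup{ fixes }\rho s,\qquad\qquad\rho^{-1}\sigma_b^j\rho\in D
\]
holds is at most $C/(2n)$.
\end{lemma}
\begin{proof}
Put $m=[G:D]/n$ and $F_s=F_D\cdot s(L)=\Lt^{D\cap G_s}$. Then $[F_s:F_D]\le d$ and $1\le[F_s:s(L)]\le dm$. We first bound the genus of $F_s$.

Let $V\subset L$ be as in Lemma~\ref{lem:Degrees}(2). Let $F'\subset F_D$ be generated by the coefficients of the polynomials $\prod_{s'\in O}(U-s'(x))\in F_D[U]$, where $x\in V$ and $O$ runs over the orbits of $D$ on $S$. We claim that $F'=F_D$. Clearly $\Fbar/F'$ is algebraic. Let $\alpha\in\Gal(\Fbar/F')$ and $s'\in O$. For each $x\in V$, there is an $s''\in O$ with $\alpha s'(x)=s''(x)$. Since $V$ is not a finite union of proper subspaces, a single $s''$ works for all $x$, and so $\alpha s'=s''$. Hence $\alpha$ is the identity on $K$ and preserves every $O$. It therefore fixes $F_D$, which proves the claim.

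For $x\in V$ and $s'\in S$, the element $s'(x)$ has degree at most $(2g+1)dm$ in $F_{s'}$. By the claim and Lemma~\ref{lem:Degrees}(1), the field $F_D$ is generated by elements of degree at most $(2g+1)dm$. So $F_s$ is generated by elements of degree at most $(2g+1)d^2m$. As $\gon(F_s)\le\gamma d$, Lemma~\ref{lem:Degrees}(3) gives
\[
  g(F_s)\le\Lambda m,\qquad\textup{where }\Lambda:=\gamma^2d^4(2g+1).
\]
Using $d\le d^2m$, we obtain
\[
  R(F_s/s(L))+R(F_s/F_D)\le4g(F_s)+2dm+2d\le8\Lambda m.
\]
Now apply~\eqref{eq:Ramification} to both extensions. We have $[G:D\cap G_s]\ge mn$, and $e_{b,D\cap G_s}$ is a multiple of both $e_{b,s}$ and $e_{b,D}$. The triangle inequality therefore gives
\[
  \EE\Big|\frac1{e_{b,s}}-\frac1{e_{b,D}}\Big|\le\frac{8\Lambda}{n}.
\]
If exactly one of the two conditions holds, then $e_{b,s}(\rho)$ and $e_{b,D}(\rho)$ are distinct and one of them is at most $6$. Their reciprocals then differ by at least $1/42$. So the probability in question is at most $336\Lambda/n=C/(2n)$.
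\end{proof}

\subsection{Proof of Theorem~\ref{thm:Geometric}(1)}\label{sec:BoundedGenus}
Let $B\subset\Omega$ be the fixed point set of $\sigma_b^j$, where $1\le j\le6$. The second condition in Lemma~\ref{lem:Compare} does not involve $s$. Applying the lemma to $s$ and to $s'$ thus shows that $B$ satisfies the hypothesis of Proposition~\ref{prop:AlmostInvariant}. Hence
\begin{equation}\label{eq:Dichotomy}
  \sigma_b^j\textup{ fixes at most $2C$ points or moves at most $2C$ points}\qquad(1\le j\le6).
\end{equation}
Let $\nu_b$ be the least $j\in\{1,\dots,6\}$ such that $\sigma_b^j$ moves at most $2C$ points, and put $\nu_b=7$ if there is no such $j$. Let $W$ be the normal subgroup of $G$ generated by the elements $\sigma_b^{\nu_b}$ with $\nu_b\le6$. Let $L_0\subset L$ be the preimage of $\Lt^W$ under any $s\in\Omega$. This field is determined by $C$ and the extension $L/K$, independently of all choices, so it is stable. The degree $[L:L_0]$ is the common size of the orbits of $W$ on $\Omega$. It remains to prove the following two claims.
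\begin{enumerate}
  \item The field $\Lt^W$ has genus at most $1$.
  \item The orbits of $W$ on $\Omega$ have size at most $d$.
\end{enumerate}

\textbf{Proof of Claim 1:} We first show that
\begin{equation}\label{eq:Signature}
  2g(K)-2+\sum_b\Big(1-\frac1{\nu_b}\Big)\le0.
\end{equation}
Suppose not. Then the left side remains positive when the sum is restricted to a suitable set of at most five places, and by Hurwitz's classical estimate it is then at least $1/42$. By~\eqref{eq:Dichotomy}, $\sigma_b$ has at most $12C$ cycles of length less than $\nu_b$, and so at most $n/\nu_b+12C$ cycles in all. The Riemann--Hurwitz formula for $L/K$ now gives $C\ge2g\ge n/42-60C$. Thus $n\le2562C$, which is impossible because $n\ge\#S>26C^2$ and $C\ge672$. This proves~\eqref{eq:Signature}.

The ramification index of the Galois extension $\Lt^W/K$ at $b$ divides $\nu_b$ whenever $\nu_b\le6$. If no $\nu_b$ equals $7$, the claim follows from~\eqref{eq:Signature} and the Riemann--Hurwitz formula. If some $\nu_b$ equals $7$, then~\eqref{eq:Signature} forces $g(K)=0$, and the values $\nu_b>1$ are either at most two in number or are exactly $2,2,7$. In both cases $\Lt^W$ has genus $0$, whatever the ramification indices at the places with $\nu_b=7$ may be.

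\textbf{Proof of Claim 2:} Let $\tau=\sigma_b^{\nu_b}$ with $\nu_b\le6$, and write $\tau^\rho=\rho^{-1}\tau\rho$. Since $\tau$ moves at most $2C$ points, Lemma~\ref{lem:Compare} gives $\Pr(\tau^\rho\notin D)\le3C/n$. Each $\tau^\rho$ moves at most $2C$ points, and it preserves every $D$-orbit if it lies in $D$. Therefore
\begin{equation}\label{eq:Escape}
  \sum_{s\in S}\Pr(\tau^\rho s\notin Ds)\le\frac{6C^2}{n}.
\end{equation}

Say that $s\in S$ is \defi{bad} for $\tau$ if some conjugate of $\tau$ sends $s$ to a point $a\notin Ds$. In this situation there is a point $a_0\in\Omega$ such that $(a_0,\tau a_0)$ lies in the $G$-orbit of $(s,a)$. Whenever $\rho s=a_0$ we have $\tau^\rho s\in G_sa$, so $\Pr(\tau^\rho s\in G_sa)\ge1/n$. The distribution of $\tau^\rho s$ is $G_s$-invariant, so all points of $G_sa$ are equally likely. At most $d-1$ of these points lie in $Ds$, because $s\notin G_sa$, and at least one does not. Hence $\Pr(\tau^\rho s\notin Ds)\ge1/(dn)$. By~\eqref{eq:Escape}, at most $6dC^2$ points of $S$ are bad for $\tau$.

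Suppose that the orbits of $W$ have size greater than $d$. Starting from the trivial group, we adjoin conjugacy classes of generators of $W$ one at a time, each time choosing a class that enlarges the orbits. This produces $\tau_1,\dots,\tau_r$ of the above form, with $r\le d$, whose normal closure $W'$ has all of its orbits of size greater than $d$. At most $6d^2C^2$ points of $S$ are bad for some $\tau_i$, while $D$ has at least $\#S/d>6d^2C^2$ orbits on $S$. So one of these $D$-orbits contains no bad point. It is then preserved by $W'$, although it has at most $d$ elements. This is a contradiction.\qed

\subsection{Descending to bounded genus}\label{sec:Descent}
The curve $X$ has bounded gonality, so it has quotients of bounded degree and bounded genus. We need such a quotient that is compatible with $f$.

\begin{prop}\label{prop:Descent}
Assume that $\gon(F)\le\gamma$. There is a stable subfield $L_1\subset L$, of genus bounded in terms of $\gamma$ and $d$, such that $[L:L_1]\le\gamma d^2$ and $L_1\cap K\ne\kbar$.
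\end{prop}
\begin{proof}
Put $\beta=\gamma d^2$. For $s,s'\in S$, the field $F\cdot s(L)\cdot s'(L)$ has gonality at most $\beta$. By Lemma~\ref{lem:Degrees}(1), so does every function field that it contains. In particular $\gon(L)\le\beta$.

For $a\ge\beta$, let $L[a]$ be the subfield of $L$ generated by all elements of degree at most $a$. It is stable, has index at most $\beta$, and has genus at most $\beta^2a$ by Lemma~\ref{lem:Degrees}(3). Define
\[
  q(a)=\beta!\,(2\beta^2a\cdot\beta!+3),\qquad a_0=\beta,\qquad a_{i+1}=\beta\,(2q(a_i)^3+1).
\]
There is an $i<\beta$ with $L[a_i]=L[a_{i+1}]$. Put $a=a_i$ and $L_1=L[a]$. It remains to show that $L_1\cap K\ne\kbar$.

Let $s,s'\in S$ and $M=s(L_1)\cdot s'(L_1)$. We claim that $M$ and $s(L)$ are linearly disjoint over $s(L_1)$. The fields $s(L_1)$ and $s'(L_1)$ have the same index in $\Lt$, and hence the same index $\mu$ in $M$. So $M$ is generated by elements of degree at most $a\mu$, and $g(M)\le\beta^2a\mu$. Let $\widehat L$ be the Galois closure of $s(L)/s(L_1)$, and let $Q$ be its Galois group, so that $\#Q\le\beta!$. Put $M_0=M\cap\widehat L$. The Riemann--Hurwitz formula for $M/M_0$ gives
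\[
  g(M_0)\le1+\frac{\beta^2a\mu}{[M:M_0]}\le1+\beta^2a\cdot\beta!.
\]
Let $M_1\subset\widehat L$ be the compositum of the $Q$-conjugates of $M_0$. By Lemma~\ref{lem:Degrees}(2), it is generated by elements of degree at most $q(a)$, so $g(M_1)\le q(a)^3$ by Lemma~\ref{lem:Degrees}(3). The field $s(L)\cap M_1$ then has genus at most $q(a)^3$, and it has index at most $\beta$ in $s(L)$. It is therefore generated by elements of degree at most $a_{i+1}$ in $s(L)$. By the choice of $i$, we conclude that $s(L)\cap M_1=s(L_1)$.

Since $M_1/s(L_1)$ is Galois, $M_1$ and $s(L)$ are linearly disjoint over $s(L_1)$, and hence so are $M_0$ and $s(L)$. Since $\widehat L/M_0$ is Galois, $M$ and $\widehat L$ are linearly disjoint over $M_0$. These two facts prove the claim.

It follows that for $\psi\in L_1$, the minimal polynomial of $s'(\psi)$ over $s(L)$ has coefficients in $s(L_1)$. In particular,
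\begin{equation}\label{eq:PartialTrace}
  \sum_{\omega\in G_ss'}\omega(\psi)\in s(L_1).
\end{equation}
Identify $L$ with the set of $G$-equivariant vectors in $\Lt^{\,\Omega}$ by $\psi\mapsto(\omega(\psi))_{\omega\in\Omega}$. Every $G$-invariant $\Omega\times\Omega$ matrix with rational entries then acts on $L$. Let $A_{s,s'}$ be the indicator matrix of the $G$-orbit of $(s,s')$. By~\eqref{eq:PartialTrace}, $A_{s,s'}$ preserves $L_1$, and hence so does $A=\sum_{s,s'\in S}A_{s,s'}$.

The matrix $A$ is symmetric and nonnegative, with constant row sums. Its graph is connected, since the component containing $S$ is a block. So the row sum is a simple eigenvalue, and the all-ones matrix is a polynomial in $A$ with rational coefficients (compare~\cite{Hoffman}). The all-ones matrix acts on $L$ as the trace to $K$. Thus the traces of all powers of any $\psi\in L_1$ lie in $L_1\cap K$, and by Newton's identities $\psi$ is algebraic over $L_1\cap K$. Therefore $L_1\cap K\ne\kbar$.
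\end{proof}

\subsection{Proof of Theorem~\ref{thm:Geometric}(2)}\label{sec:ProofGeometric}
Let $L_1$ be as in Proposition~\ref{prop:Descent}. The stable function fields $L_1$ and $L_1\cap K$ define maps $f_1\colon X_1\to Z_1$ and $h_1\colon Y\to Z\to Z_1$ over $k$. The set $S_1=S(f_1,h_1)$ contains the restriction to $L_1$ of every $s\in S$. Hence $\#S_1\ge\#S/(\gamma d^2)$ and $K_{S_1}\subset K_S$. The genus of $L_1$ is bounded in terms of $\gamma$ and $d$, so part (1) applies to $(f_1,h_1)$ as soon as $\#S$ exceeds a constant depending only on $\gamma$ and $d$. We take the resulting field $L_0$, and $K_0=K_{S_1}$.\qed

\section{Proof of Theorem~\ref{thm:Structure}}\label{sec:ProofStructure}

Let $\widetilde X$ be the normalization of $Z$ in the Galois closure of $k(X)/k(Z)$, and let $\Gamma$ be the Galois group. The scheme $\widetilde X$ need not be geometrically connected. Let $z\in Z(\kbar)$ be a point that is not a branch point of $f$ and has $X_d(z)\neq\emptyset$. Then $[k(z):k]\le d$.

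Choose $\tilde z\in\widetilde X(\kbar)$ above $z$. Evaluation at $\tilde z$ is a bijection from the set of $Z$-morphisms $\omega\colon\widetilde X\to X$ onto $f^{-1}(z)$. Let $\Delta\le\Gamma$ be the decomposition group, that is, the subgroup such that $\Delta\tilde z$ is the $\Gal(\kbar/k(z))$-orbit of $\tilde z$. Then the $\Delta$-orbit of $\omega$ has size $[k(\omega(\tilde z)):k(z)]$, and the image $y$ of $\tilde z$ in $\widetilde X/\Delta$ is rational over $k(z)$. Let $Y$ be the geometric component of $\widetilde X/\Delta$ containing $y$. Its field of definition $k_Y\supset k$ is contained in $k(z)$.

As $z$ varies, only finitely many maps $h\colon Y\to Z$ arise in this way. After discarding finitely many $z$, we may assume that each of them arises from infinitely many $z$. Then each $Y$ has infinitely many points of degree at most $d$ over $k_Y$. So $\gon(\kbar(Y))\le2d$ by Theorem~\ref{thm:Frey}.

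Return to a given $z$, and let $\widetilde Y$ be the geometric component of $\widetilde X$ containing $\tilde z$. The cover $\widetilde Y\to Y$ is Galois, and its group is a subgroup of $\Delta$. Embed $\kbar(\widetilde Y)$ in an algebraic closure of $\kbar(Y)$. Each $\omega$ then gives an embedding $(\omega|_{\widetilde Y})^*$ of $\kbar(X)$, and these embeddings are distinct because the points $\omega(\tilde z)$ are. If $\omega(\tilde z)\in X_d(z)$, then the embedding has at most $d$ conjugates over $\kbar(Y)$, so it belongs to $S=S(f,h)$. Hence $\#S\ge\#X_d(z)$.

Let $X\to Z'$ be the map corresponding to $K_S$. Its composition with $\omega|_{\widetilde Y}$ is the same for all $\omega$ with $\omega(\tilde z)\in X_d(z)$. Evaluating at $\tilde z$ shows that $X_d(z)$ lies in one fiber of $X\to Z'$.

Now apply Theorem~\ref{thm:Geometric}(2) over $k_Y$ with $\gamma=2d$, and let $N(d)$ be the resulting constant $N_0$. If $\#X_d(z)>N(d)$, we obtain a diagram~\eqref{eq:Diagram} over $k_Y\subset k(z)$ with $\deg u\le2d^4$, and one diagram serves for all $z$ with the same $Y$. For the last assertion we use Theorem~\ref{thm:Geometric}(1) instead, noting that
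\[
  26d^3\big(672\cdot4d^6(2g+1)\big)^2<2\cdot10^8(2g+1)^2d^{15}.
\]
This completes the proof.\qed

\begin{proof}[Proof of Corollary~\ref{cor:Indecomposable}]
If the conclusion fails, then the last assertion of Theorem~\ref{thm:Structure} gives $f=w\circ v\circ u$ with $\deg u\le d<\deg(v\circ u)$ and $v$ special. So $\deg v>1$, and indecomposability forces $u$ and $w$ to be isomorphisms. Then $f$ is special, contrary to hypothesis.
\end{proof}

\section{Proof of Theorem~\ref{thm:Main}}\label{sec:ProofMain}

In view of Theorem~\ref{thm:Structure}, it remains to treat special maps. This is the only place where the degree over $\Q$ matters.

\begin{prop}\label{prop:Special}
For every $d$ there is a constant $c_0(d)$ with the following property. Let $v\colon X_0\to Z_0$ be a special map over a number field $k$, and suppose that $z_0\in Z_0(\kbar)$ is not a branch point of $v$. Then $v^{-1}(z_0)$ contains at most $c_0(d)$ points $x$ with $[k(x):\Q]\le d$.
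\end{prop}
\begin{proof}
By Theorem~\ref{thm:Merel}, there is an integer $r=r(d)$ that kills every root of unity, and every rational torsion point of an elliptic curve, over every number field of degree at most $2d^2$. We show that $c_0(d)=\max(60,6r^2)$ works. We may assume that $z_0\in Z_0(k)$ and that $\deg v>60$.

Let $E\to Z_0$ be the Galois closure of $v$ over $\kbar$, with group $G_0$, and let $e\in E$ lie above $z_0$. The pointed cover $(E,e)$ has no nontrivial automorphisms, and it is isomorphic to each of its Galois conjugates. So it descends to $k$. If $E$ has genus $1$, let $T\le G_0$ be the subgroup of translations. If $E$ has genus $0$, then $G_0$ is cyclic or dihedral because $\#G_0>60$, and we let $T$ be its largest cyclic subgroup. In both cases $T$ is abelian, normal of index at most $6$, and preserved by $\Gal(\kbar/k)$. Thus $E'=E/T$ is a curve over $k$, and the image $e'$ of $e$ is a $k$-point.

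Let $P$ be the normalization of $X_0\times_{Z_0}E'$. It has at most $6$ geometric components, and each is a quotient of $E$ by a subgroup of $T$. The points of $P$ above $e'$ are the pairs $(x,e')$ with $x\in v^{-1}(z_0)$, and $(x,e')$ has residue field $k(x)$. Suppose that a geometric component $P_0$ contains such a point $p_0=(x_0,e')$ with $[k(x_0):\Q]\le d$. Then $P_0$ is defined over $k(x_0)$. We count the points $(x,e')$ of $P_0$ with $[k(x):\Q]\le d$.

If $E$ has genus $1$, then $(P_0,p_0)\to(E',e')$ is an isogeny. Each point being counted lies in its kernel and is rational over the field $k(x_0,x)$, which has degree at most $d^2$ over $\Q$. So it lies in $P_0[r]$, and there are at most $r^2$ such points.

If $E$ has genus $0$, then $P_0\to E'$ is a cyclic cover of genus $0$ curves, which we may assume has degree greater than $1$. Its two ramification points are rational over an extension of $k(x_0)$ of degree at most $2$. Over this extension, choose the coordinate on $P_0$ that sends them to $0$ and $\infty$ and sends $p_0$ to $1$. The points being counted are then roots of unity of degree at most $2d^2$, so there are at most $r$ of them.
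\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Exclude the finitely many $z$ that are exceptional in Theorem~\ref{thm:Structure}. For each of the finitely many diagrams~\eqref{eq:Diagram}, exclude also the images in $Z$ of the points of $Z'$ that lie above branch points of $v$. Let $z$ be any other point, and let $\Sigma\subset X_d(z)$ be the set of $x\in f^{-1}(z)$ with $[k(x):\Q]\le d$.

If $\#\Sigma>N(d)$, then there is a diagram over $k(z)$ for which $u(\Sigma)$ lies in a single unramified fiber of $v$. Since $k(z)\subset k(x)$, the point $u(x)$ is rational over $k(x)$ for each $x\in\Sigma$. Proposition~\ref{prop:Special}, applied over $k(z)$, gives $\#u(\Sigma)\le c_0(d)$. So we may take $c(d)=\max(N(d),\,2d^4c_0(d))$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Poly}]
Part (1) is the case $d=[k:\Q]$ of Theorem~\ref{thm:Main}. For (2), we may assume that $P$ involves $x$, so that $t$ is nonconstant on every geometric component of $P=0$. We exclude the finitely many $\alpha$ lying below singular points. A root $\xi$ of $P(\alpha,x)$ of degree at most $d$ then gives a smooth point $(\alpha,\xi)$ of degree at most $d^2$. The geometric component through this point is defined over $\Q(\alpha,\xi)$, and all geometric components are conjugate. So if such a point exists, there are at most $d^2$ components. Apply Theorem~\ref{thm:Main} to the function $t$ on the smooth projective model of each component, over its field of definition.
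\end{proof}

\section{Examples}\label{sec:Examples}

\subsection{A lower bound for $c(d)$}
Let $f(x)=x^{d!}$ over $\Q$. For every $a\in\Q^\times$, the fiber over $a^{d!}$ contains $a\zeta$ for every root of unity $\zeta$ of order at most $d$. Hence $c(d)\ge\sum_{j\le d}\varphi(j)\gg d^2$.

\subsection{The map $u$ is needed}
Let $m\ge3$ and $k=\Q(\zeta_m)$. Let $u\in k(x)$ be a general rational function of degree $2$, and put $f=u^m$. For all but finitely many $a\in k$, the fiber over $a^m$ consists of $2m$ points of degree at most $2$ over $k$. These points lie in a single fiber of $X\to Z'$ only if $Z'=Z$. However $f$ is not special, since its Galois closure has ramification indices $m,m,2,2$.

\subsection{The map $Z'\to Z_0$ is needed}
Let $k=\Q(\zeta_m)$, and let $p\in k[t]$ be squarefree of degree at least $5$ with $p(0)\ne0$. Let $X$ and $Z$ be the curves $y^2=p(x^m)$ and $y^2=p(t)$, and let $f(x,y)=(x^m,y)$. For $a\in k^\times$, the fiber over $(a^m,\sqrt{p(a^m)})$ consists of $m$ points of degree at most $2$ over $k$. Every curve between $X$ and $Z$ has genus at least $2$, so none of them is the target of a special map. Thus a threshold independent of the genus of $X$ requires us to allow $Z_0\ne Z'$. In this example $v$ is the map $x\mapsto x^m$ on $\mathbb P^1$.

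\begin{thebibliography}{EHK12}

\bibitem[AH91]{AH} D. Abramovich and J. Harris, \emph{Abelian varieties and curves in $W_d(C)$}, Compositio Math. \textbf{78} (1991), 227--238.

\bibitem[CHZ]{CHZ} A. Carney, R. Hortsch, and M. Zieve, announced work on the near-injectivity of polynomial functions on number fields, unpublished.

\bibitem[CZ26]{CZ} P. Corvaja and U. Zannier, \emph{Rational and integral values of rational functions at rational points}, with an appendix by D. Masser, arXiv:2608.28255.

\bibitem[DM11]{DM} M. DeVos and B. Mohar, \emph{Small separations in vertex transitive graphs}, preprint, 2011.

\bibitem[EHK12]{EHK} J. Ellenberg, C. Hall, and E. Kowalski, \emph{Expander graphs, gonality, and variation of Galois representations}, Duke Math. J. \textbf{161} (2012), 1233--1275.

\bibitem[Fal94]{Faltings} G. Faltings, \emph{The general case of S. Lang's conjecture}, Barsotti Symposium in Algebraic Geometry, Academic Press, 1994, 175--182.

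\bibitem[Fre94]{Frey} G. Frey, \emph{Curves with infinitely many points of fixed degree}, Israel J. Math. \textbf{85} (1994), 79--83.

\bibitem[GR01]{GR} C. Godsil and G. Royle, \emph{Algebraic graph theory}, Graduate Texts in Mathematics 207, Springer, 2001.

\bibitem[Ham96]{Hamidoune} Y. O. Hamidoune, \emph{An isoperimetric method in additive theory}, J. Algebra \textbf{179} (1996), 622--630.

\bibitem[Hof63]{Hoffman} A. J. Hoffman, \emph{On the polynomial of a graph}, Amer. Math. Monthly \textbf{70} (1963), 30--36.

\bibitem[KN26]{KN} B. Kadets and D. Neftin, \emph{Hilbert irreducibility for algebraic points}, arXiv:2606.10584.

\bibitem[Mad71]{Mader} W. Mader, \emph{Minimale $n$-fach kantenzusammenh\"angende Graphen}, Math. Ann. \textbf{191} (1971), 21--28.

\bibitem[Maz77]{Mazur} B. Mazur, \emph{Modular curves and the Eisenstein ideal}, Publ. Math. IH\'ES \textbf{47} (1977), 33--186.

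\bibitem[Mer96]{Merel} L. Merel, \emph{Bornes pour la torsion des courbes elliptiques sur les corps de nombres}, Invent. Math. \textbf{124} (1996), 437--449.

\bibitem[NZ24]{NZ} D. Neftin and M. Zieve, \emph{Monodromy groups of indecomposable coverings of bounded genus}, preprint, 2024.

\bibitem[Sti09]{Stichtenoth} H. Stichtenoth, \emph{Algebraic function fields and codes}, 2nd ed., Graduate Texts in Mathematics 254, Springer, 2009.

\bibitem[Wat70]{Watkins} M. E. Watkins, \emph{Connectivity of transitive graphs}, J. Combinatorial Theory \textbf{8} (1970), 23--29.

\end{thebibliography}

\end{document}
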